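# The Bochner–Riesz problem on closed manifolds with unstable geodesics

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, endpoints included, the exponents for which Bochner–Riesz means converge in $L^p$ on every closed Riemannian $n$-manifold. Between the Stein–Tomas exponents the condition is $\delta\ge\frac{n-1}{2}|\frac1p-\frac12|$. It is necessary on every surface of negative Euler characteristic, on generic surfaces, and on every quarter-pinched negatively curved manifold. In particular, the Carleson–Sjölin theorem fails on these surfaces. We also show that the Euclidean Bochner–Riesz range fails whenever the geodesic flow has positive entropy.

## 1. Introduction

Let $M$ be a closed, connected, smooth Riemannian manifold of dimension $n\ge2$. For $\delta\ge0$ and $1\le p\le\infty$ put
$$S^\delta_\lambda=(1+\lambda^{-2}\Delta)_+^\delta,\qquad \alpha=\alpha(p)=\Big|\frac1p-\frac12\Big|,\qquad p_c=\frac{2(n+1)}{n-1}.$$
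We say that $\mathrm{BR}(p,\delta)$ holds if $\sup_{\lambda>0}\|S_\lambda^\delta\|_{L^p\to L^p}<\infty$. For $p<\infty$ this is equivalent to $S_\lambda^\delta f\to f$ in $L^p$ for all $f\in L^p$. The Bochner–Riesz problem asks when it holds.

### Previous results

By transplantation to $\mathbb R^n$ (Mityagin; Kenig–Stanton–Tomas [KST]), Herz's condition
$$\delta>n\alpha-\tfrac12 \tag{1}$$
is necessary on every $M$. Sogge [So1] proved in 1987 that (1) is sufficient when $\max(p,p')\ge p_c$. This is still the range in which sharp results are known on general closed manifolds; see the introduction of [MNSS].

For $p_c'<p<p_c$, interpolation shows that $\delta>\frac{n-1}2\alpha$ suffices. The Euclidean conjecture predicts the larger range $\delta>\max(0,n\alpha-\frac12)$. That prediction is correct on flat 2-tori, by Carleson–Sjölin [CS], and on surfaces with periodic geodesic flow [MSS].

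For $n\ge3$, Minicozzi and Sogge [MS] constructed special metrics whose local oscillatory integrals violate the Euclidean bounds; see also [DGGZ]. Such local obstructions do not occur when $n=2$, and by §7 they never reach the exponent $\frac{n-1}{2}\alpha$. In a noncompact setting, Lee and Ryu [LR] found non-Euclidean necessary conditions for the Hermite operator.

### New results

Consider two hypotheses.

* **(H)** $M$ has a closed geodesic whose linearized Poincaré map has $n-1$ eigenvalues, counted with multiplicity, of one common modulus greater than $1$. For $n=2$ this just means a hyperbolic closed geodesic.
* **(P)** The sectional curvatures of $M$ lie in $[-4\kappa,-\kappa]$ for some $\kappa>0$.

**Theorem 1.** *Let $1\le p\le\infty$.*

*(a) On every $M$, $\mathrm{BR}(p,\delta)$ holds if (1) holds and*
$$\delta\ge\tfrac{n-1}{2}\,\alpha. \tag{2}$$

*(b) If $M$ satisfies (H) or (P), then $\mathrm{BR}(p,\delta)$ holds if and only if (1) and (2) hold.*

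The new assertions are the necessity of (2), and its sufficiency in the case of equality.

Every closed manifold carries a metric satisfying (H): insert a tube of curvature $-1$ around a closed curve. So (1) and (2) describe exactly the range valid for all metrics, in every dimension. Part (b) also solves the problem completely on:

* every surface whose geodesic flow has positive topological entropy, since it has a hyperbolic closed geodesic [Ka, LS]. This includes every metric on a surface of negative Euler characteristic [Pa], and a $C^2$-open dense set of metrics on any closed surface [Co];
* the standard torus of revolution, whose inner equator is hyperbolic;
* every compact negatively curved locally symmetric space.

For example, on these surfaces the means converge in $L^4$ if and only if $\delta\ge1/8$. On the round sphere every $\delta>0$ suffices.

A weaker conclusion holds more generally. For a unit speed geodesic $\gamma$, let $\mathcal S_\gamma(t)$ be the map $(J(0),J'(0))\mapsto(J(t),J'(t))$ on normal Jacobi fields. Put
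$$\mu=\lim_{t\to\infty}t^{-1}\log\sup_\gamma\|\mathcal S_\gamma(t)\|.$$

**Theorem 2.** *If $\mu>0$, then $\mathrm{BR}(p,\delta)$ implies $\delta\ge\alpha/40$. Thus there is no $p\ne2$ for which all means of positive order converge.*

Positive topological entropy implies $\mu>0$. Theorem 2 therefore covers every metric on a manifold whose fundamental group grows exponentially [Pa], and hence all negatively curved manifolds. It also covers a $C^2$-open dense set of metrics on any closed manifold [Co]. We do not determine the exact threshold in this generality.

### Method

The decoupling step in §5 parallels Schippa's paper on the Hermite wave equation [Sc]. He freezes coefficients on regions where the phase linearizes, rescales anisotropically to obtain an elliptic surface, and decouples. He then passes from propagator bounds to Riesz means.

We pass in the opposite direction, and under (P) use decoupling to prove *lower* bounds. A wave concentrated in a $\lambda^{-1/2}$-tube can spread to unit size in time $O(\log\lambda)$. Bounded Riesz means control the propagator for such times at only a logarithmic cost. The main task is to prove that the wave really becomes flat in $L^p$.

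Spreading along unstable manifolds is familiar in semiclassical analysis [CP, SVT]. The argument of §5 is a weighted form of the induction used for variable-coefficient and refined decoupling [BHS, GIOW, ILX].

**Conventions.** Put $d=n-1$. By duality we take $p\ge2$, and $p=2$ is trivial. For $p\ge p_c$, (1) implies (2) and Theorem 1 is known. So *in proving Theorem 1 we assume $2<p<p_c$*, where (2) implies (1). The parameter $\lambda$ is large, and $X\lessapprox Y$ means $X\le C_\eta\lambda^\eta Y$ for every $\eta>0$.

## 2. A test for divergence

Define
$$A=\frac{-\Delta-\lambda^2}{2\lambda},\qquad U(t)=e^{-itA}.$$

**Lemma 3.** *Assume $\mathrm{BR}(p,\delta)$. Suppose that for all large $\lambda$ there are $T=O(\log\lambda)$ and $f,\tilde f\in C^\infty(M)$ with*
$$\|f\|_2\approx1,\quad \|Af\|_2\lesssim1,\quad \|U(T)f-\tilde f\|_2=o(1),\quad \|f\|_{p'}\|\tilde f\|_p\lessapprox\lambda^{-\beta}.$$
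*Then $\delta\ge\beta$.*

*Proof.* Fix $L\ge1$ and an integer $N>\delta+1$. For $F\in C_c^\infty(-L,L)$ set
$$G(s)=\frac{(-1)^N}{\Gamma(N-\delta-1)}\int_s^\infty(u-s)^{N-\delta-2}F^{(N)}(u)\,du .$$
Then $G=0$ for $s>L$. Integrating by parts when $s<-2L$, we get $|G(s)|\lesssim\|F\|_{C^N}(1+|s|)^{-\delta-2}$. The semigroup law for fractional integrals and the bound $A\ge-\lambda/2$ give
$$F(A)=\frac1{\Gamma(\delta+1)}\int_{-\lambda/2}^{L}(s-A)_+^\delta\, G(s)\,ds .$$
Since $(s-A)_+^\delta=(s+\lambda/2)^\delta S^\delta_{\sqrt{\lambda^2+2\lambda s}}$, it follows that
$$\|F(A)\|_{p'\to p'}\lesssim\lambda^\delta\|F\|_{C^N}.$$

By Chebyshev's inequality there is a fixed $\chi\in C_c^\infty(\mathbb R;[0,1])$ with $\langle\chi(A)f,f\rangle\ge\frac12\|f\|_2^2$. Take $F(s)=\chi(s)e^{-iTs}$. Then $\langle F(A)f,U(T)f\rangle=\langle\chi(A)f,f\rangle$, so
$$1\lesssim|\langle F(A)f,\tilde f\rangle|\lesssim\lambda^\delta(\log\lambda)^N\|f\|_{p'}\|\tilde f\|_p .\qquad\square$$

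We will also use Duhamel's inequality for a smooth family $u_t$:
$$\|U(T)u_0-u_T\|_2\le\int_0^T\|(-i\partial_t+A)u_t\|_2\,dt. \tag{3}$$

## 3. Gaussian beams: proof of Theorem 2

Let $(s,y)\in\mathbb R\times\mathbb R^d$ be Fermi coordinates along a geodesic. They form charts, with uniform bounds, on boxes of a fixed small size. If $R(s)$ is the Jacobi curvature matrix, then
$$g^{ss}=1+R(s)y\cdot y+O(|y|^3),\qquad g^{sj}=O(|y|^2),\qquad g^{ij}=\delta_{ij}+O(|y|^2),$$
and the Christoffel symbols are $O(|y|)$. With $Y=\lambda^{1/2}y$ this gives
$$e^{-i\lambda s}Ae^{i\lambda s}=-i\partial_s+\tfrac12\big(-\Delta_Y+R(s)Y\cdot Y\big)+\lambda^{-1/2}\mathcal E. \tag{4}$$
Here $\mathcal E$ is a differential operator in $(s,Y)$ of order at most two, with coefficients $O(\langle Y\rangle^3)$.

A *Lagrangian family* is a matrix $\mathcal J$ of $d$ independent real normal Jacobi fields with vanishing Wronskians. **The zeros of $\det\mathcal J$ are isolated.** Indeed, $\mathcal J'(s_0)$ maps $\ker\mathcal J(s_0)$ isomorphically onto $(\operatorname{ran}\mathcal J(s_0))^\perp$. So the determinant vanishes to order exactly $\dim\ker\mathcal J(s_0)$.

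**The beam** (cf. [Ra]). Solve $Z''+RZ=0$ with $Z(0)=I$ and $Z'(0)=iI$. The Wronskian identities are
$$Z^tZ'=Z'^tZ,\qquad Z^*Z'-Z'^*Z=2iI.$$
They show that $Z$ is invertible with $\|Z^{-1}\|\le\|Z'\|$. They also show that $\Gamma=Z'Z^{-1}$ is symmetric, with $\operatorname{Im}\Gamma=(ZZ^*)^{-1}$. Since $\Gamma'=-\Gamma^2-R$, the function
$$v(s,Y)=(\det Z)^{-1/2}e^{i\Gamma Y\cdot Y/2}$$
is annihilated by the main part of (4). Moreover,
$$\|v(s,\cdot)\|_q=c_q|\det Z(s)|^{1/q-1/2}. \tag{5}$$

**Choice of geodesic.** Define $T_0$ by $e^{\mu T_0}=\lambda^{1/40}$. By submultiplicativity, some geodesic has $\|\mathcal S(T_0)\|\ge\lambda^{1/40}$.

The positive symplectic matrix $\mathcal S(T_0)\mathcal S(T_0)^t$ has orthonormal eigenvectors $e_1,\dots,e_d$ spanning a Lagrangian subspace, with eigenvalues $\sigma_j^2\ge1$ and $\sigma_1=\|\mathcal S(T_0)\|$. Let $J_j$ be the Jacobi field with data $e_j$ at $T_0$. The real matrix $ZZ^*$ is the upper left block of $\mathcal S\mathcal S^t$. Hence $ZZ^*\ge\sum_j\sigma_j^2J_jJ_j^t$, and
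$$|\det Z(s)|\ge\lambda^{1/40}\,|\det(J_1(s),\dots,J_d(s))|.$$
The last determinant has isolated zeros, and its initial data, including the geodesic, range over a compact set. So the maximum of its modulus on $[T_0,T_0+1]$ is uniformly bounded below. Its derivative is uniformly bounded. Thus, for a fixed small $\ell>0$, there is $T\in[T_0,T_0+1]$ with
$$|\det Z(s)|\gtrsim\lambda^{1/40}\quad\text{for }|s-T|\le\ell. \tag{6}$$

**The error.** Fix $0\ne\varphi\in C_c^\infty(-\ell,\ell)$, and a cutoff $\chi(y)$ of small support equal to $1$ near $0$. Set
$$u_t=\lambda^{d/4}e^{i\lambda s}\varphi(s-t)\chi(y)\,v(s,\lambda^{1/2}y).$$
By the definition of $\mu$, we have $\|Z\|,\|Z'\|\le G:=\lambda^{1/32}$ on $[-1,T+1]$. Therefore $\Gamma,\Gamma',\Gamma''$ are $O(G^2),O(G^4),O(G^6)$ respectively.

Derivatives of $v$ of order at most two are then $O(G^8\langle Y\rangle^4|v|)$, and $\|\langle Y\rangle^7v\|_{L^2(dY)}\lesssim G^7$. Terms with derivatives of $\chi$ are $O(\lambda^{-\infty})$. By (4),
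$$\|(-i\partial_t+A)u_t\|_2\lesssim\lambda^{-1/2}G^{15}=\lambda^{-1/32}.$$

So $\|U(T)u_0-u_T\|_2=o(1)$ by (3). Also $\|u_0\|_2\approx1$ and $\|Au_0\|_2\lesssim1$. By (5) and (6),
$$\|u_0\|_{p'}\lesssim\lambda^{-d\alpha/2},\qquad\|u_T\|_p\lesssim\lambda^{d\alpha/2-\alpha/40}.$$
Lemma 3 proves Theorem 2. $\square$

## 4. Necessity of (2) under (H)

The sharp exponent requires following the wave until it has almost unit width, long after the Gaussian approximation has failed.

Put $h=1/\lambda$. The operator $hA$ has semiclassical principal symbol $H=\frac12(|\xi|^2-1)$, with Hamiltonian flow $\Phi_t$. We use the semiclassical calculus and the following fixed-time facts ([Zw, Chs. 4, 11, 14, 15]; [DG, §3]). Remainders are in $L^2$ operator norm.

* **(E1)** For a fixed, possibly matrix-valued, $a\in C_c^\infty(T^*M)$, we have $\|\operatorname{Op}(a)\|\le\sup\|a\|+o(1)$ and $U(-t)\operatorname{Op}(a)U(t)=\operatorname{Op}(a\circ\Phi_t)+O(h)$.
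* **(E2)** Fix $\rho<\frac12$. Suppose $a,b$ are supported in a fixed compact set and their $k$-th derivatives are $O(h^{-\rho k})$ for all $k$. If $b=1$ near $\Phi_t(\operatorname{supp}a)$, then $(1-\operatorname{Op}(b))U(t)\operatorname{Op}(a)=O(h^\infty)$, uniformly in such $a,b$.

**Geometry.** Let $\gamma\subset\{H=0\}$ be the periodic orbit in (H). Its local weak unstable manifold $\mathcal W\subset\{H=0\}$ is a smooth Lagrangian submanifold of $T^*M$.

The unstable Jacobi fields form a Lagrangian family. By §3, the projection $\mathcal W\to M$ is therefore nonsingular along some short arc of $\gamma$. In Fermi coordinates write this arc as $I=\{(s,0;1,0):|s|\le\ell\}$. Near $I$ we have $\mathcal W=\{\xi=d\phi(x)\}$ for a smooth real $\phi$. Put
$$q=(\xi_{y_j}-\partial_{y_j}\phi)_{j=1}^d .$$
Then $(q,H)$ is a system of defining functions for $\mathcal W$ near $I$.

Fix a small $\varepsilon>0$. Let $t_0$ be a large multiple of the period and put $\Phi=\Phi_{t_0}$, which fixes $I$ pointwise. Let $E$ be the common modulus of its expanding eigenvalues. The other eigenvalues have modulus $1$ or $E^{-1}$.

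By local invariance of $\mathcal W$,
$$q\circ\Phi=Cq+bH\quad\text{near }I, \tag{7}$$
with a smooth matrix $C$ and vector $b$. On $I$, the matrix $C$ is the map induced by $D\Phi$ on $T\{H=0\}/T\mathcal W$, which is isomorphic to the stable space. By the spectral radius formula we can fix $t_0$ so large that, near $I$,
$$\|D\Phi\|\le\tfrac14E^{1+\varepsilon},\qquad\|C\|\le\tfrac12E^{-1+\varepsilon}. \tag{8}$$
Cut off $q,C,b$ outside a neighbourhood of $I$, so that they lie in $C_c^\infty$ and the bound on $C$ holds everywhere. Put $Q=\operatorname{Op}(q)$.

**Initial data.** Take nonzero $\varphi\in C_c^\infty(-\ell,\ell)$ and $\chi\in C_c^\infty(\mathbb R^d)$, and let
$$f=\lambda^{d/4}e^{i\lambda s}\varphi(s)\chi(\lambda^{1/2}y).$$
By (4), and because $\partial_y\phi=O(|y|)$,
$$\|f\|_2\approx1,\quad\|Af\|_2\lesssim1,\quad\|f\|_{p'}\lesssim\lambda^{-d\alpha/2},\quad\|Qf\|_2\lesssim h^{1/2}.$$
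Set $f_k=U(kt_0)f$ and $\theta_k=h^{1/2-\varepsilon}E^{(1+\varepsilon)k}$. Let $k_*=O(\log\lambda)$ be the largest integer with $\theta_{k_*}\le h^\varepsilon$.

**Step 1: the wave stays near $I$.** Choose $\chi_k$ equal to $1$ on the $\theta_k$-neighbourhood of $I$ and supported in the $2\theta_k$-neighbourhood, with $j$-th derivatives $O(\theta_k^{-j})$. Put $e_k=\|(1-\operatorname{Op}(\chi_k))f_k\|_2$.

Nonstationary phase gives $e_0=O(h^\infty)$. By (8), $\chi_{k+1}=1$ near $\Phi(\operatorname{supp}\chi_k)$. So (E2) gives $e_{k+1}\le C_0e_k+O(h^\infty)$, uniformly for $k<k_*$. Since $C_0^{k_*}=h^{-O(1)}$, all $e_k$ with $k\le k_*$ are $O(h^\infty)$.

Consequently, for these $k$, $\operatorname{Op}(a)f_k=O(h^\infty)$ for every fixed symbol $a$ of order zero that vanishes near $I$.

**Step 2: the wave approaches $\mathcal W$.** We have $\|Af_k\|_2=\|Af\|_2\lesssim1$. By (E1), (7), (8) and Step 1,
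$$\begin{aligned}\|Qf_{k+1}\|_2&\le\|\operatorname{Op}(C)Qf_k\|_2+\|\operatorname{Op}(b)\,hAf_k\|_2+O(h)\\&\le E^{-1+\varepsilon}\|Qf_k\|_2+O(h).\end{aligned}$$
Since $E^{(1+\varepsilon)k_*}\approx h^{-1/2+2\varepsilon}$, iteration yields
$$\|Qf_{k_*}\|_2\lesssim h^{1/2}E^{-(1-\varepsilon)k_*}+h\lesssim h^{1-3\varepsilon}.$$

**Step 3: the wave is flat.** Let $\psi$ be a fixed cutoff, equal to $1$ near $I$ and supported close to $I$. Quantize it with kernel supported in the coordinate patch. Then $\tilde f=\operatorname{Op}(\psi)f_{k_*}$ equals $U(k_*t_0)f$ up to $O(h^\infty)$ in $L^2$.

Each component of $(\xi-d\phi)\psi$ is a combination of $q$ and $H$ with $C_c^\infty$ coefficients. Hence $\|(-ih\,\partial_x-\partial_x\phi)\tilde f\|_2\lesssim h^{1-3\varepsilon}$, which means
$$\|e^{-i\phi/h}\tilde f\|_{H^1}\lesssim h^{-3\varepsilon}.$$
As $\alpha<1/n$, Sobolev embedding gives $\|\tilde f\|_p\lesssim\lambda^{3\varepsilon}$. Lemma 3 gives $\delta\ge d\alpha/2-3\varepsilon$. Letting $\varepsilon\to0$ proves (2). $\square$

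## 5. Decoupling for WKB waves

Under (P) the expansion rates may differ. The wave can then wrap around $M$ many times in the fast directions before it has spread in the slow ones. The following proposition controls the resulting interference.

**Proposition 4.** *Fix $0<\varepsilon<\frac14$, $2\le p\le p_c$, and balls $B'\Subset B\subset M$. Put $\theta=\lambda^{-1/2+\varepsilon}$. Consider at most $\lambda^{C}$ triples consisting of $\phi_j\in C^\infty(B;\mathbb R)$, $a_j\in C_c^\infty(B')$ and $w_j\in[\lambda^{-C},\lambda^C]$. Suppose that, uniformly in the indices:*

1. *$|\nabla\phi_j|=1$, and $|\nabla^k\phi_j|\lessapprox1$ for each $k\ge2$;*
2. *$|\nabla^ka_j|\lessapprox w_j^{1/2}$ for each $k\ge0$;*
3. *$|\nabla\phi_i-\nabla\phi_j|\gtrsim\theta$ on $\operatorname{supp}a_i\cap\operatorname{supp}a_j$ for $i\ne j$.*

*Then*
$$\Big\|\sum_ja_je^{i\lambda\phi_j}\Big\|_p\lessapprox W^{1/2},\qquad W=\sum_jw_j .$$

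We use the Bourgain–Demeter theorem [BD] in the following form. Suppose functions $F_\sigma$ on $\mathbb R^n$ have Fourier supports within $O(K^{-2})$ of caps of radius $O(K^{-1})$ on a bounded piece of the paraboloid. Suppose the centres of the caps are $\gtrsim K^{-1}$ separated. Then for $2\le p\le p_c$ and $\eta>0$,
$$\Big\|\sum F_\sigma\Big\|_p\le C_\eta K^\eta\Big(\sum\|F_\sigma\|_p^2\Big)^{1/2}. \tag{9}$$

*Proof.* **Labels.** Near any point of $S^*M$ there are coordinates $(x,\Xi)$, with $\Xi\in\mathbb R^d$ constant along geodesics. To define $\Xi$, follow the geodesic to a fixed transversal hypersurface and record its tangential momentum.

Multiply $a_j$ by the members of a fixed partition of unity on $S^*M$, evaluated at $(x,d\phi_j(x))$. We may then assume that $(x,d\phi_j(x))$ lies in a small compact subset of one such chart whenever $x\in\operatorname{supp}a_j$. Put $\xi_j(x)=\Xi(x,d\phi_j(x))$ wherever this is defined.

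Fix a large integer $N$ and let $K=\lfloor\theta^{-1/N}\rfloor$, so that $K^{10}\le\lambda^\varepsilon$. For $1\le l\le N$ let $\mathcal D_l$ be the grid of cubes of side $K^{-l}$ in $\mathbb R^d$. Write $c_\tau$ for the centre of a cube $\tau$.

Take a partition of unity $(\beta_\tau)_{\tau\in\mathcal D_N}$ with $\operatorname{supp}\beta_\tau\subset2\tau$ and $k$-th derivatives $O(\theta^{-k})$. For a coarser cube, let $\beta_\tau$ be the sum over its descendants in $\mathcal D_N$. It has the same two properties. Define
$$u_\tau=\sum_j\beta_\tau(\xi_j)a_je^{i\lambda\phi_j},\qquad m_\tau(x)=\sum_{j:\,\xi_j(x)\in2\tau}w_j,\qquad \mathcal I_\tau=\int_{m_\tau>0}|u_\tau|^pm_\tau^{1-p/2}.$$
We claim that for $\tau\in\mathcal D_l$ with $l<N$,
$$\mathcal I_\tau\lessapprox\sum_{\sigma\text{ child of }\tau}\mathcal I_\sigma+O(\lambda^{-\infty}). \tag{10}$$

This suffices. For $\tau\in\mathcal D_N$, hypothesis 3 leaves only $O(1)$ nonzero terms in $u_\tau(x)$. Thus $|u_\tau|^2\lessapprox m_\tau$, and $\sum_{\mathcal D_N}\mathcal I_\tau\lessapprox W$. Iterating (10) and using $m_\tau\le W$, we get
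$$\Big\|\sum_ja_je^{i\lambda\phi_j}\Big\|_p^p\lesssim K^{dp}\,W^{p/2-1}\sum_{\tau\in\mathcal D_1}\mathcal I_\tau\lessapprox K^{dp}\,W^{p/2}.$$
Here $K\le\lambda^{1/(2N)}$, and $N$ is arbitrarily large.

**Rescaling.** To prove (10), put
$$\rho=K^{-l},\qquad\Lambda=\lambda\rho^2\ge\lambda^{2\varepsilon},\qquad r=K^3/\Lambda\le K^{-17}.$$
The geodesics with $\Xi=c_\tau$ smoothly foliate the region under consideration. Cover $\operatorname{supp}u_\tau$ by tubes $Q=\{|s|\le r,\ |y|\le\rho r\}$, in Fermi coordinates along the leaves, so that the doubles $2Q$ have bounded overlap.

Fix $Q$. Write $y=\rho z$ and $X=(s,z)$, and define
$$\psi_j(X)=\rho^{-2}\big(\phi_j(s,\rho z)-s\big),\qquad\text{so that}\quad e^{i\lambda\phi_j}=e^{i\lambda s}e^{i\Lambda\psi_j}.$$
Near the lifted central geodesic, $S^*M$ is given by $\xi_s=1+F(s,y,\xi_y)$, where $F=\sqrt{1-|\xi_y|^2}-1+O(|y|^2)$. In the same variables, $\Xi(s,0,0)=c_\tau$. Hence the functions
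$$\tilde F(X,\zeta)=\rho^{-2}F(s,\rho z,\rho\zeta),\qquad\tilde\Xi(X,\zeta)=\rho^{-1}\big(\Xi(s,\rho z,\rho\zeta)-c_\tau\big)$$
are uniformly smooth for small $X$ and bounded $\zeta$. Moreover $\tilde F(0,\zeta)=-\frac12|\zeta|^2+O(K^{-2})$, and $\tilde\Xi(0,\cdot)$ is uniformly bi-Lipschitz. Where $d\phi_j$ is near the central geodesic,
$$\partial_s\psi_j=\tilde F(X,\partial_z\psi_j),\qquad\xi_j=c_\tau+\rho\,\tilde\Xi(X,\partial_z\psi_j). \tag{11}$$

**Freezing the phases.** Call $j$ *active* for a child $\sigma$ if $\xi_j\in2\sigma$ somewhere on $2Q$. At such a point $\partial_z\psi_j=O(1)$.

By hypothesis 1, pure $z$-derivatives of $\psi_j$ of order at least two are $\lessapprox1$. Differentiating (11) then shows that all derivatives of $\psi_j$ of positive order are $\lessapprox1$, as long as $\partial_z\psi_j$ stays bounded. Since $r\le K^{-17}$, a continuity argument extends these bounds to all of $2Q$. In particular, $\nabla\psi_j$ varies by at most $K^{-3}$ there.

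For active $j$ we conclude:

* **(a)** $\xi_j(2Q)\subset3\sigma\subset2\tau$.
* **(b)** $\nabla\psi_j(2Q)$ lies within $O(K^{-2})$ of the cap $\{(-\frac12|\zeta|^2,\zeta):|\zeta-\zeta_\sigma|\lesssim K^{-1}\}$. Here $\zeta_\sigma$ is defined by $c_\tau+\rho\tilde\Xi(0,\zeta_\sigma)=c_\sigma$, and these centres are $\gtrsim K^{-1}$ separated.

Let $\chi_Q$ be a bump function adapted to $2Q$ and equal to $1$ on $Q$. Since $\rho/\theta\le1/r$, the $k$-th $X$-derivatives of $\chi_Q\beta_\sigma(\xi_j)a_j$ are $\lessapprox w_j^{1/2}r^{-k}$.

Consider the Fourier transform of $\chi_Q\beta_\sigma(\xi_j)a_je^{i\Lambda\psi_j}$ at distance $D\ge\Lambda K^{-2}$ from $\Lambda\nabla\psi_j(2Q)$. Each integration by parts gains a factor $\lessapprox(rD)^{-1}\le K^{-1}$. So, up to $O(\lambda^{-\infty})$ in $L^p$, the functions $\chi_Qe^{-i\lambda s}u_\sigma$ satisfy the hypotheses of (9) after dilation by $\Lambda$. Therefore
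$$\|u_\tau\|_{L^p(Q)}\lessapprox\Big(\sum_\sigma\|u_\sigma\|_{L^p(2Q)}^2\Big)^{1/2}+O(\lambda^{-\infty}). \tag{12}$$

**The weights.** Let $M_\sigma$ be the sum of $w_j$ over the $j$ active for $\sigma$. Discard children with $M_\sigma=0$, since for them $u_\sigma=0$ on $2Q$. We have $m_\sigma\le M_\sigma$ on $2Q$. By (a) and the bounded overlap of the cubes $3\sigma$, we also have $\sum_\sigma M_\sigma\lesssim\inf_Qm_\tau$. Hölder's inequality gives
$$\Big(\sum_\sigma\|u_\sigma\|_{L^p(2Q)}^2\Big)^{p/2}\le\Big(\sum_\sigma M_\sigma\Big)^{p/2-1}\sum_\sigma M_\sigma^{1-p/2}\|u_\sigma\|_{L^p(2Q)}^p .$$
Combining this with (12),
$$\int_Q|u_\tau|^pm_\tau^{1-p/2}\lessapprox\sum_\sigma\int_{2Q}|u_\sigma|^pm_\sigma^{1-p/2}+O(\lambda^{-\infty}).$$
The error remains negligible because nonzero weights are at least $\lambda^{-C}$. Summing over $Q$ proves (10). $\square$

## 6. Necessity of (2) under (P)

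Rescale the metric so that $\kappa=1$. Let $\pi:\tilde M\to M$ be the universal cover. Take polar coordinates $(r,\omega)$ about $o\in\tilde M$, with volume element $\Theta\,dr\,d\omega$. We regard $\omega$ as a unit vector in $T_o\tilde M$. For $r\ge1$, the comparison theorems give
$$|\nabla\omega|\lesssim e^{-r},\qquad1\le\Theta\lesssim e^{2dr},\qquad0\le\nabla^2r\le C.$$
Fix a small $\varepsilon>0$, and put $\theta=\lambda^{-1/2+\varepsilon}$ and $T=\log(1/\theta)$. Fix $\ell\in(0,1)$ with $4\ell$ less than the injectivity radius of $M$.

**Lemma 5.** *For $k\ge1$ and $r\ge1$,*
$$|\nabla^kr|+|\nabla^k\log\Theta|+|\nabla^k\omega|\le C_kr^{N_k}.$$
*Where $|r-T|\le10$, we also have $|\nabla^k\omega|\lessapprox\theta$.*

*Proof.* Put $V=\nabla r$ and $S=\nabla^2r$. Then
$$\nabla_VS=-S^2-\mathrm{Rm}(\cdot,V)V,\qquad V\log\Theta=\operatorname{tr}S,\qquad V\omega=0.$$
For a tensor $F$ and a vector $Y$,
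$$(\nabla_V\nabla F)(Y)=\nabla_Y(\nabla_VF)-\nabla_{SY}F+\mathrm{Rm}(V,Y)F.$$
Differentiate the equation for $S$ exactly $k$ times using this rule. Every term containing $\nabla^kS$ has the form $-S$ acting on one index of $\nabla^kS$. Since $S\ge0$, such terms do not increase $|\nabla^kS|$ along rays.

The other terms are polynomials in $V$, derivatives of the curvature, and lower derivatives of $S$. Integrating from $r=1$ gives polynomial growth, by induction on $k$. The same argument then applies to $\log\Theta$ and $\omega$.

For the last claim, interpolate on unit balls between $|\nabla\omega|\lesssim\theta$ and the bounds just proved for derivatives of arbitrarily high order. $\square$

**Lemma 6.** *Let $0\le t\le T$. Suppose that $x_1\ne x_2$, $\pi x_1=\pi x_2$, $|\omega(x_1)-\omega(x_2)|\le2\theta$, and $r(x_1),r(x_2)\in[t+2,t+2+\ell]$. Then*
$$\nu:=|\pi_*\nabla r(x_1)-\pi_*\nabla r(x_2)|\gtrsim\theta.$$

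*Proof.* Along a Jacobi field, $4|J|^2+|J'|^2$ has logarithmic derivative of absolute value at most $4$, because $\|R\|\le4$. So the time-$s$ geodesic flow is $Ce^{2|s|}$-Lipschitz.

Let $c_i$ be the projection of the ray from $o$ to $x_i$, and suppose $r_1=r(x_1)\le r(x_2)$. Comparing the two geodesics from both ends gives, for $0\le s\le r_1$,
$$\operatorname{dist}(c_1(s),c_2(s))\le\ell+C\min\big(\theta e^{2s},\nu e^{2(r_1-s)}\big)\le\ell+C\sqrt{\theta\nu}\,e^{r_1}\le\ell+C'\sqrt{\nu/\theta}.$$
If $\nu/\theta$ is small enough, this is at most $2\ell$. By continuity the lifts from $o$ also stay within $2\ell$ of each other. Then $\operatorname{dist}(x_1,x_2)\le3\ell$, which forces $x_1=x_2$, a contradiction. $\square$

**The wave.** Fix a direction $\omega_0$ and a nonzero $\varphi\in C_c^\infty(2,2+\ell)$. Let $\chi$ be a bump function supported in the unit ball, with $\chi(0)=1$. Define
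$$a_t=\varphi(r-t)\,\Theta^{-1/2}\,\theta^{-d/2}\chi\Big(\frac{\omega-\omega_0}\theta\Big),\qquad u_t(x)=\sum_{\pi\tilde x=x}a_t(\tilde x)e^{i\lambda r(\tilde x)}.$$
Since $\Delta r=\partial_r\log\Theta$,
$$(-i\partial_t+A)(a_te^{i\lambda r})=-\frac1{2\lambda}e^{i\lambda r}\Delta a_t .$$

Put $b=\Delta a_t$, where $0\le t\le T$. Lemma 5 gives $\|b\|_{L^2(\tilde M)}\lessapprox\theta^{-2}$. The squared $L^2(M)$ norm of the periodization of $be^{i\lambda r}$ is
$$\sum_\gamma\int_{\tilde M}b\;\overline{b\circ\gamma}\;e^{i\lambda(r-r\circ\gamma)},$$
where $\gamma$ runs over the deck transformations. Only $\lambda^{O(1)}$ terms are nonzero.

For $\gamma\ne1$, Lemma 6 gives $|\nabla(r-r\circ\gamma)|\gtrsim\theta$ on the support. By Lemma 5, each integration by parts gains a factor $\lessapprox(\lambda\theta^2)^{-1}=\lambda^{-2\varepsilon}$. These terms are therefore negligible, and
$$\|(-i\partial_t+A)u_t\|_2\lessapprox\lambda^{-2\varepsilon}.$$
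By (3), $\|U(T)u_0-u_T\|_2=o(1)$. The projection $\pi$ is injective on $\operatorname{supp}a_0$, which has measure $O(\theta^d)$. Hence
$$\|u_0\|_2\approx1,\qquad\|Au_0\|_2\lesssim1,\qquad\|u_0\|_{p'}\lesssim\theta^{d\alpha}.$$

**Flatness.** By Lemma 5, choose $\varrho=(\log\lambda)^{-C_1}$ such that $|\nabla\log\Theta|\le1/\varrho$ where $|r-T|\le10$. Decompose $u_T$ by a partition of unity at scale $\varrho$. There are $\lessapprox1$ pieces, and all derivatives of the cutoffs are $\lessapprox1$.

Consider one piece, supported in a ball $D$ of radius $\varrho$. It lies well inside one of finitely many fixed balls $B$ of radius $\ell$. Let $D_j$ be the lifts of $D$ that meet $\operatorname{supp}a_T$, and let $\phi_j$ be $r$ on the corresponding lift of $B$.

By Lemmas 5 and 6, this piece satisfies the hypotheses of Proposition 4 with $w_j=\theta^{-d}\sup_{D_j}\Theta^{-1}$. The $D_j$ are disjoint, and $\Theta$ varies by a bounded factor on each. They all lie in $\{|\omega-\omega_0|\lesssim\theta,\ |r-T|\le10\}$. Thus
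$$\sum_jw_j\lesssim\varrho^{-n}\theta^{-d}\sum_j\int_{D_j}dr\,d\omega\lesssim\varrho^{-n}\lessapprox1.$$
Hence $\|u_T\|_p\lessapprox1$. Lemma 3 gives $\delta\ge(\frac12-\varepsilon)d\alpha$, and letting $\varepsilon\to0$ proves (2). $\square$

## 7. Sufficiency, including the endpoint

Let $M$ be arbitrary, $2<p<p_c$, $\delta\ge d\alpha/2$, and $P=\sqrt{-\Delta}$.

Away from $t=0$, the Fourier transform of $(1-\tau^2)_+^\delta$ has the form $\sum_\pm e^{\pm it}b_\pm(t)$, where $b_\pm$ are symbols of order $-1-\delta$. A dyadic decomposition in $t$ gives
$$S_\lambda^\delta=F_0(P/\lambda)+\sum_{k\ge1}2^{-k\delta}V_k,\qquad V_k=\int e^{i2^ku}b_k(u)\cos(ur_kP)\,du,\quad r_k=2^k/\lambda.$$
Here $F_0$ is an even Schwartz function, so $F_0(P/\lambda)$ is uniformly bounded on $L^p$. The $b_k$ are uniformly smooth and supported in $\frac12\le|u|\le2$. In particular $\|V_k\|_{2\to2}\lesssim1$. Fix a small $r_*>0$.

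**Long times: $r_k\ge r_*$.** For $\tau\ge0$, the multiplier of $V_k$ is $O((1+|\tau-\lambda|)^{-N})$ for every $N$. Sogge's cluster estimate [So2, §5.1] states that
$$\|\mathbf 1_{[\tau,\tau+1]}(P)\|_{2\to p}\lesssim(1+\tau)^{d\alpha/2},\qquad2\le p\le p_c.$$
Since $M$ has finite volume, $\|V_k\|_{p\to p}\lesssim\|V_k\|_{2\to p}\lesssim\lambda^{d\alpha/2}$. As $\delta>0$, these terms sum to $O(\lambda^{d\alpha/2-\delta})=O(1)$.

**Short times: $r_k<r_*$.** Multiply the metric by $r_k^{-2}$, which does not change $L^p$ operator norms. On balls of radius $10$, the rescaled metrics are uniformly smooth and close to Euclidean.

By finite propagation speed, the kernel of $V_k$ is supported where the rescaled distance is at most $2$. The Hadamard parametrix and stationary phase (cf. [So2, Lemma 5.1.3]) express it as
$$2^{kd/2}\sum_\pm e^{\pm i2^k\operatorname{dist}(x,y)}a_\pm(x,y)+O(1).$$
The amplitudes are uniformly smooth and supported where $\frac14\le\operatorname{dist}(x,y)\le4$.

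After localizing and freezing one $y$-coordinate, the phase satisfies the Carleson–Sjölin condition with definite second fundamental form. For such phases and frequency $2^k$, the oscillatory integral operator from $L^q(\mathbb R^{n-1})$ to $L^q(\mathbb R^n)$ has norm
$$O_\eta\big(2^{k(-n/q+\eta)}\big)\qquad\text{for }q>\tfrac{2(n+2)}n,\ \eta>0,$$
uniformly under small smooth perturbations of the phase. This is due to Hörmander [Hö] for $n=2$ and Lee [Le] for $n\ge3$; see also [GHI]. Integrating in the frozen coordinate and summing over balls, we obtain
$$\|V_k\|_{q\to q}\lesssim2^{k(n\alpha(q)-1/2+\eta)}.$$

Choose $q$ with $\max\big(p,\frac{2(n+2)}n\big)<q<p_c$. Then $n\alpha(q)-\frac12<d\alpha(q)/2$. Interpolation with $L^2$ gives
$$\|V_k\|_{p\to p}\lesssim2^{k(d\alpha/2-\eta')}$$
for some $\eta'>0$. So the short-time terms are summable as well.

This proves Theorem 1(a). Together with §4 and §6, it proves Theorem 1(b). $\square$
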